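\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,left=2.25cm,right=2.25cm,top=3cm,bottom=3cm]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\Q}{{\sf Q}}
\newcommand{\sx}{{\sf x}}
\newcommand{\sy}{{\sf y}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Eulerian orientations of planar $p$-angulations]{Universality for Eulerian orientations\\ of planar $p$-angulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count planar maps with $2n$ faces, all of degree $p$, equipped with an Eulerian orientation. For every $p\ge3$ we prove that their number is asymptotic to $\kappa_p\,\mu_p^n/(n\log n)^2$. This is the law predicted for central charge~$1$. For Eulerian orientations it was previously derived from closed-form generating functions, and none is known here, even for triangulations. We express the generating function through the moment of inertia of a planar domain, and show that its first singularity occurs when this domain develops $p$ corners.
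\end{abstract}
\maketitle

\section{Introduction}

An orientation of a planar map is \emph{Eulerian} if in-degree and out-degree agree at each vertex. It is the gradient of a height function on the faces, so one expects a large random Eulerian orientation to describe a free boson coupled to two-dimensional gravity. For such a theory, of central charge $1$, the number of rooted configurations of size $n$ should be of order
\begin{equation}\label{law}
\frac{\mu^n}{n^2(\log n)^2},
\end{equation}
with only $\mu$ depending on the family of maps \cite{KM,Kostov,ZJ}.

Bousquet-M\'elou and Elvey Price \cite{BEP} proved \eqref{law} for general maps and for 4-valent maps by finding the generating functions explicitly. With Zinn-Justin \cite{BEPZ,EPZ} they placed both results in the theta function solution of the six-vertex model, which goes back to Kostov \cite{Kostov}. These two families have since been counted with further parameters \cite{BEP2}, and the second one bijectively \cite{ADS}. To our knowledge, \eqref{law} has not been proved for Eulerian orientations of any family of maps that lacks such a solution.

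Here we prove it for triangulations, quadrangulations, and all $p$-angulations. Fix $p\ge3$. Let $q_n$ be the number of planar maps with $2n$ faces, all of degree $p$, equipped with an Eulerian orientation and a marked edge. Loops and multiple edges are allowed. Such a map has $(p-2)n+2$ vertices, and we set
\[
\Q(t)=\sum_{n\ge1}q_n\,t^{(p-2)n+2}=t^p+3\binom p2t^{2p-2}+\cdots .
\]
By duality, $q_n$ also counts height functions on rooted $p$-regular bipartite planar maps. Let $t_c$ be the radius of convergence of $\Q$.

\begin{Theorem}\label{thm:main}
For every $p\ge3$ there is a constant $\kappa_p>0$ such that, with $\mu_p=t_c^{\,2-p}$,
\[
q_n\sim\kappa_p\,\frac{\mu_p^{\,n}}{n^2(\log n)^2}\qquad(n\to\infty).
\]
\end{Theorem}

In place of a closed form we use a geometric description of $\Q$. Throughout the paper we write
\[
\alpha=\frac1{p-1},\qquad X=x^p,\qquad J=x^{1+\alpha},\qquad
\Lambda(x)=\frac{X}{X-1}-\frac{\alpha J}{J-1}.
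\]

\begin{Theorem}\label{thm:domain}
For $0<t\le t_c$ there are a Jordan domain $D$, invariant under conjugation and under rotation by $2\pi/p$, and a positive measure $\nu$ of mass $t$ on a segment $[0,a]\subset\overline D$, such that
\[
t=\frac1\pi\int_D dA,\qquad \Q(t)=\frac1\pi\int_D|x|^2\,dA-\frac{t^2}2 .
\]
The function $|x|^2$ on $\partial D$ extends to a function $Y$, holomorphic in $D$ minus the $p$ rotated copies of $[0,a]$. For $x\in(0,a)$,
\begin{equation}\label{G}
d\nu=-\frac p\pi\Im Y(x+i0)\,\frac{dx}x,\qquad
2\Re Y(x+i0)=G(x):=x^{1+\alpha}+\int\Lambda(x/x')\,d\nu(x').
\end{equation}
For $t<t_c$ the curve $\partial D$ is analytic. For $t=t_c$ it has $p$ corners, one of them at $a$, of interior angle $\theta\in(0,\pi)$ given by $1+\cos\theta=aG'(a)/G(a)$, and the density of $\nu$ vanishes linearly at $a$.
\end{Theorem}

In Section~\ref{sec:dec} we decompose one class of maps in two ways. Comparing the results gives $D$ and \eqref{G} (Section~\ref{sec:dom}), which we turn into convolution equations in Section~\ref{sec:strip}. Two other kinds of singularity could occur before the corners appear. One is a degeneration of $\nu$ at $a$, as for maps without orientation; Lemma~\ref{lem:tip} excludes it. The other is a zero mode of the linearised equations, as for trees; we exclude it by an area identity in Section~\ref{sec:lin}. Both theorems are proved in Section~\ref{sec:asy}. Section~\ref{sec:final} credits the sources of the method and lists open problems.

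\section{Two decompositions of labelled maps}\label{sec:dec}

A \emph{labelled map} is a planar map with integer labels on its vertices, adjacent labels differing by $1$. By duality \cite{BEP}, $\Q$ counts labelled maps whose vertices all have degree $p$, rooted at an edge labelled $(0,1)$, with a weight $t$ per face.

\begin{Definition}
A \emph{disc} of degree $k$ is a labelled map with a root vertex of degree $k$ and label $1$, all of whose neighbours have label $0$. One edge at the root vertex is marked, and all other vertices have degree $p$.

An \emph{island} of degree $k$ is a labelled map in the plane with $k$ dangling half-edges, or \emph{legs}, in its outer face, one of them marked. All vertices have degree $p$, legs included. Vertices incident to the outer face have positive labels, and those carrying a leg have label $1$.
\end{Definition}

Let $w_k(t)$ count discs by faces and $u_k(t)$ count islands by inner faces. Since labelled maps are bipartite, both series vanish unless $p\mid k$. If $p\mid k$, both are non-zero. This is clear for $w_k$ and $u_p$. One adds $p$ legs to an island by joining a leg to a new vertex labelled $2$, itself joined by $1$ and $p-2$ edges to two new vertices labelled $1$.

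Let $H_k(g^\circ,g^\bullet)$ count planar maps with properly bicoloured vertices, rooted at an edge whose white end has degree $k$. Each face has weight $t$, each other white vertex of degree $d$ has weight $g^\circ_d$, and each black vertex of degree $d$ has weight $g^\bullet_d$. Write $u=(u_d)_d$ and $e_p=(\mathbf 1_{d=p})_d$.

\begin{Proposition}\label{prop:dec}
We have $w_k=H_k(u,u)=H_k(2u,e_p)$ and $\Q=\sum_ku_kw_k$.
\end{Proposition}

\begin{proof}
Take a disc. Split its non-root vertices into those with label $\ge1$ and those with label $\le0$, and call \emph{clusters} the components of the two induced subgraphs. The \emph{hull} of a cluster is the cluster together with the contents of all its faces, except the face containing the root vertex. Two hulls are nested or disjoint, so the maximal hulls partition the non-root vertices.

An edge leaving a hull starts from the cluster itself, and so has labels $0,1$. With these edges as legs, a maximal hull is therefore an island, or the image of an island under $\ell\mapsto1-\ell$. Contracting the maximal hulls gives a bicoloured map. Conversely, substitute islands for the non-root white vertices of a bicoloured map and reflected islands for the black ones. The outer boundary of an island is connected and its legs lead to label $0$, so the pieces are the maximal hulls of the result. Hence $w_k=H_k(u,u)$.

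Now use the three classes of labels $\ge1$, $0$ and $\le-1$. A maximal hull is a single vertex of label $0$ and degree $p$, an island, or the image of an island under $\ell\mapsto-\ell$. This gives $w_k=H_k(2u,e_p)$.

Finally, in a map counted by $\Q$, take the positive cluster at the root edge, and fill all its faces except the one containing that edge. This is an island, and contracting it leaves a disc of the same degree.
\end{proof}

The next lemma reduces singularity analysis to a neighbourhood of $t_c$. Put $q_0=1$, $\widetilde\Q(s)=\sum_{n\ge0}q_ns^n$ and $s_c=t_c^{p-2}$. Lemma~\ref{lem:pos} will show that $\widetilde\Q(s_c)<\infty$.

\begin{Lemma}\label{lem:aper}
The series $\widetilde\Q$ is analytic at every point $s\ne s_c$ of the circle $|s|=s_c$.
\end{Lemma}

\begin{proof}
Cut the root edge into two dangling edges, each remembering the label of its missing end. A map with $2n$ vertices now has $pn+1$ edges; for $n=0$ we take a bare edge. A \emph{dipole} is a pair of vertices with labels $\ell,\ell'$, joined by $p-1$ consecutive edges, whose two remaining edges lead to labels $\ell',\ell$ respectively. Distinct dipoles are disjoint, because $2(p-1)>p$.

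A map with some marked dipoles is thus obtained in a unique way from another map by inserting a chain of dipoles in each edge. By inclusion--exclusion, maps without dipoles are counted by $C(\sigma)=\sum_nq_n\sigma^n(1+\sigma)^{-pn-1}$. So $C$ has non-negative coefficients, and
\[
\widetilde\Q(s)=(1+\sigma(s))\,C(\sigma(s)),\qquad\text{where }\sigma=s(1+\sigma)^p=s+ps^2+\cdots .
\]
In particular $\sigma(s_c)$ and $C(\sigma(s_c))$ are finite. At the other points of the circle, the Fuss--Catalan series $\sigma$ is analytic and $|\sigma(s)|<\sigma(s_c)$.
\end{proof}

\section{From generating functions to a planar domain}\label{sec:dom}

We recall the enumeration of bicoloured maps, or dually of hypermaps \cite[Ch.~8]{Eynard}, \cite{AB}, up to a rescaling of the parameter $\xi$. For finitely supported weights, the equations
\begin{equation}\label{slices}
\sx=\xi+[\xi^{\le0}]\sum_dg^\bullet_d\,\sy^{d-1},\qquad
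\sy=\frac t\xi+[\xi^{\ge-1}]\sum_dg^\circ_d\,\sx^{d-1}
\end{equation}
define Laurent polynomials $\sx=\xi+\sum_{k\ge0}\sx_k\xi^{-k}$ and $\sy=R/\xi+\sum_{k\ge0}\sy_k\xi^k$. Their coefficients are power series in $t$ and the weights, with non-negative coefficients, and
\begin{equation}\label{hyper}
\partial_tH_k=[\xi^0]\sx^k,\qquad
\sx\sy=\sum_dg^\circ_d\,\sx^d+t+\sum_{k\ge1}H_k\sx^{-k}.
\end{equation}
We need two consequences. Differentiating the second identity in $t$ at fixed $\sx$, and using $\sum_{k\ge0}([\xi^0]\sx^k)\,\sx^{-k-1}=1/(\xi\partial_\xi\sx)$, gives
\begin{equation}\label{bracket}
\xi\,(\partial_\xi\sx\,\partial_t\sy-\partial_t\sx\,\partial_\xi\sy)=1 .
\end{equation}
Next, $\sx^{d-1}d\sx$ and $\sy^{d-1}d\sy$ have no residue, so $R-t=\sum k\sx_k\sy_k=R[\xi^1]\sum g^\bullet_d\sy^{d-1}$. Hence $(\sy(R/\xi),\sx(R/\xi))$ solves \eqref{slices} with the colours exchanged, and $\sy(\xi)=\sx(R/\xi)$ when $g^\circ=g^\bullet$.

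Define the following series in $X=x^p$:
\[
U=\sum_ku_kx^k,\qquad W=t+\sum_kw_kx^{-k},\qquad Y=U+W .
\]

\begin{Lemma}\label{lem:pos}
We have $t_c<\infty$ and $\Q(t_c)<\infty$. There are non-negative, continuous, non-decreasing functions $r,f_k,R,c_k$ of $t\in(0,t_c]$, with $r^2\sim R\sim t$ at $0$, such that the following hold.
\begin{enumerate}
\item Let $f(\omega)=r\omega+\sum_{k\ge1}f_k\omega^{-k}$ and $b=f(1)$. Then $f_k=0$ unless $p\mid k+1$, and
\[
f_{p-1}>0,\qquad \textstyle\sum kf_k\le r,\qquad b\le2,\qquad U(b)<\infty .
\]
The function $W(f(\omega))$ is holomorphic for $|\omega|>1$ and continuous up to $|\omega|=1$, where $Y(f(\omega))=|f(\omega)|^2$.
\item Let $\rho=p-1$, and put
\[
X(\zeta)=R^{p-1}\frac{(1+\zeta)^p}{\zeta^{p-1}},\qquad a=X(\rho)^{1/p},\qquad Z(\zeta)=\frac R\zeta+\sum_{k\ge0}c_k\zeta^k .
\]
Then $a\le b$, $Z(-1)=0$ and $\sum kc_k\rho^k\le R/\rho$. At $X=X(\zeta)$, the function $W$ is holomorphic for $|\zeta|>\rho$ and continuous up to $|\zeta|=\rho$, where $Z=2U+W$.
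\item For $t<t_c$ and $p\mid k$ we have $w_k'(t)\ge c\,k^{-1/2}a^k$, with $c>0$ depending only on $p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix $t<t_c$. All $u_k(t)$ and $w_k(t)$ are finite, since $\Q=\sum u_kw_k$. In both models of Proposition~\ref{prop:dec}, freeze the weights at $u_d(t)\mathbf 1_{d\le N}$, with $N\ge p$, and give faces a weight $\tau<t$. Then $H_k\le w_k(t)$, so the series $\partial_\tau H_k$ converge. So do all coefficients of $\sx$ and $\sy$, because $\sx_k\le\partial_\tau H_{k+1}$ and $R^{p-1}\le\sx_{p-1}$.

In the model $(u,u)$, let $r$ be the square root of its series $R$, and let $f(\omega)=\sx(r\omega)$. Then $\sy(r\omega)=f(1/\omega)$ and $f_k=r^k\sy_k$. At $\xi=r$, identity \eqref{bracket} reads $f'(1)(\partial_\tau\sx+\partial_\tau\sy)=1$. Thus $f'(1)>0$, that is, $\sum kf_k<r$. As $f_{p-1}\ge r^{p-1}$, we get $r\le1$ and $b\le2$. By \eqref{hyper} we have $H_k\le\tau b^k$, so the second identity there holds for real $\omega>1$. Letting $\omega\downarrow1$ gives $\sum g_d^\circ b^d+\tau+\sum H_kb^{-k}=b^2$.

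Now let $N\to\infty$, $\tau\uparrow t$, and then $t\uparrow t_c$. All coefficients increase, so the inequalities persist in weak form and $U(b)+W(b)\le4$. Hence $t_c\le4$ and $\Q(t_c)\le16$. By \eqref{hyper}, $f(\omega)f(1/\omega)-U(f(\omega))$ is a uniform limit on $|\omega|=1$ of polynomials in $1/\omega$. This provides the continuation of $W(f(\omega))$ and proves (1).

In the model $(2u,e_p)$ all exponents of $\sy$ are $-1$ modulo $p$, so $\sx=\xi+R^{p-1}\xi^{1-p}$. Put $\zeta=\xi^p/R^{p-1}$ and $Z=\sx\sy$. Then $\sx^p=X(\zeta)$. At $\zeta=\rho$ we have $\partial_\xi\sx=0$, so \eqref{bracket} gives $Z'(\rho)<0$, which is the bound on the $c_k$. Moreover $\partial_\tau H_k=\binom k{k/p}R^{k(p-1)/p}\ge ck^{-1/2}a^k$. Since $w_k\le4b^k$, this yields $a\le b$. We pass to the limit as before, and obtain (2). Part (3) follows because the $u_d$ increase with $t$. The limits $r^2$, $f_k/r^k$, $R$ and $c_k$ are power series in $t$ with non-negative coefficients, which gives continuity.
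\end{proof}

The conditions $\sum kf_k\le r$ and $f_{p-1}>0$ make $f$ injective on $|\omega|\ge1$, and give $\Re f'>0$ on the unit circle when $\omega^p\ne1$. Let $D$ be the Jordan domain bounded by the image of this circle, and let $\cD$ be its image in the $X$-plane. We have $[0,b)\subset D\subset\{|x|<b\}$.

\begin{Proposition}\label{prop:G}
Let $0<t\le t_c$. There is a positive measure $\nu$ on $[0,a]$, with bounded density and mass $t$, such that $w_k=\int x^kd\nu$ for $p\mid k$ and \eqref{G} holds. Moreover
\begin{gather}
\Q=\frac12\int x^{1+\alpha}\,d\nu-\frac{1+\alpha}4\,t^2,\label{Qlin}\\
0<aG'(a)<2G(a).\label{slope}
\end{gather}
The open region $\cH$ enclosed by the curve $X(\{|\zeta|=\rho\})$ is contained in $\cD$, and $\cD\setminus\overline\cH\neq\emptyset$.
\end{Proposition}

\begin{proof}
Consider the Jordan curve $C_0$ given by
\[
\zeta=e^{ip\varphi}\frac{\sin(p-1)\varphi}{\sin\varphi},\quad\text{equivalently}\quad
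1+\zeta=e^{i(p-1)\varphi}\frac{\sin p\varphi}{\sin\varphi},\qquad|\varphi|\le\frac\pi p .
\]
Apart from the point $\rho$, it lies in $|\zeta|<\rho$. The functions $X(\zeta)$ and $J(\zeta)=R(1+\zeta)^{1+\alpha}/\zeta$ are real on $C_0$, with $J=X^\alpha$. By the argument principle, $X(\zeta)$ maps the outside of $C_0$ conformally onto the complement of $[0,a^p]$, and $J(\zeta)$ maps the inside onto the complement of $[0,a^{1+\alpha}]$. The upper half of $C_0$ corresponds to $X+i0$ and to $J-i0$.

Between $C_0$ and $|\zeta|=\rho$ we have $|X|\le a^p$. So $W=Z-2U$ continues $W$ to all $X\notin[0,a^p]$, with continuous boundary values. For $|\zeta|\le\rho$ we have $|\Im\sum c_k\zeta^k|\le\sum kc_k\rho^{k-1}|\Im\zeta|\le R|\Im\zeta^{-1}|$. Therefore
\begin{equation}\label{imZ}
0\le-\Im Z\le2R\,|\Im\zeta^{-1}|\qquad(|\zeta|\le\rho,\ \Im\zeta>0).
\end{equation}
Define $\nu$ as in \eqref{G}. It is positive, since $\Im Y=\Im Z$ on $C_0$, and its density is bounded, since $Z(-1)=0$. Cauchy's formula for $W/X$ in the $X$-plane, and for $(Z-J)/J$ in the $J$-plane, gives
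\[
W=\int\frac{X}{X-X'}\,d\nu(x'),\qquad Z=J-\alpha\int\frac{J}{J-J'}\,d\nu(x').
\]
On the cut, $2\Re Y=Z(J-i0)+W(X-i0)$, which is \eqref{G}. Also $2\Q=\int2U\,d\nu=\int G\,d\nu-t^2$. Using $\Lambda(x)+\Lambda(1/x)=1-\alpha$ we obtain \eqref{Qlin}.

If $X=e^{2\tau}$ then $2\Lambda=1-\alpha+\coth\tau-\alpha\coth\alpha\tau$. Thus $\Lambda$ increases from $0$ to $1-\alpha$, so $G'(a)>0$ and $G(a)>a^{1+\alpha}$. On $C_0$,
\[
|\Im\zeta^{-1}|=\frac{\sin p\varphi}{\sin(p-1)\varphi}\,|\sin\varphi|\le\pi\alpha ,
\]
so \eqref{imZ} gives $d\nu\le2p\alpha R\,dx/x$. Since $a^{1+\alpha}=J(\rho)>p\alpha R$,
\[
aG'(a)\le(1+\alpha)a^{1+\alpha}+2p\alpha R\int_1^\infty\Lambda'
=(1+\alpha)a^{1+\alpha}+(1-\alpha)p\alpha R<2a^{1+\alpha}.
\]
This proves \eqref{slope}.

Finally, if $X\in\overline\cH$ and $\Im X>0$, then $2\Im Y=\Im Z+\Im W<0$. But $Y$ is real on $\partial\cD$. So $\partial\cD$ can meet $\overline\cH$ only at its two real points, and it avoids the open set $\cH$. As $\cH$ is connected and contains $0$, the last claim follows.
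\end{proof}

The integrals $\frac1{2\pi i}\oint_{\partial D}Y^j\,dx/x$, for $j=1,2$, equal $t$ and $t^2+2\Q$. Since $Y=x\bar x$ on $\partial D$, Green's formula gives the two integral formulas of Theorem~\ref{thm:domain}.

\section{The equations in a strip}\label{sec:strip}

For $0<L\le\infty$ let $\Pi_L(z)=\prod_{n\in\ZZ}\tanh^2\frac\pi2(z-2nL)$, keeping only $n=0$ if $L=\infty$. This function identifies the strip $|\Im z|<1/2$, modulo $z\mapsto-z$ and $z\mapsto z+2L$, with the unit disc. The number $\Pi_L(L)$ increases from $0$ to $1$ with $L$. Let $\Psi$ be the Riemann map from the disc to $\cD$, with $\Psi(0)=0$ and $\Psi'(0)>0$. Define $L=L(t)$ and $x(z)$ by
\[
\Psi(\Pi_L(L))=a^p,\qquad x(z)^p=\Psi(\Pi_L(z)),\qquad x\ge0\text{ on }\RR .
\]
Then $L=\infty$ exactly when $a=b$, and $L<\infty$ for small $t$. By Rad\'o's theorem \cite[Ch.~2]{Pom}, $\Psi$ depends continuously on $t$, uniformly on the closed disc, because $f$ does. So $L$ is continuous with values in $(0,\infty]$.

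The real line is mapped to the cut, and the line $\Im z=1/2$ to the boundary. Regard $Y$ as a function of $z$ in $0<\Im z<1/2$, and extend it by reflection to $0<\Im z<1$. Put
\[
P(s)=Y(s+\tfrac i2)=|x(s+\tfrac i2)|^2,\qquad K(s)=\frac1{2\cosh\pi s},\qquad h_L=\frac1p\log\Pi_L .
\]
Poisson's formula for a strip, applied to $\Re Y$ and to $\log|x|$, gives
\begin{equation}\label{chain}
P=K*G(x),\qquad\text{where }\ \log x=K*\log P+h_L .
\end{equation}
At complex arguments, the same convolutions give $Y(z+i/2)$ and $\log x(z)$.

Let $\gamma$ be the polygonal path through $0$, $i/4$, $2L+i/4$, $2L$. By periodicity its second half can be translated by $-2L$, and this defines $\gamma$ for $L=\infty$ too. For $\chi$ bounded and holomorphic in a sector containing $x(\gamma)$, Cauchy's theorem gives
\begin{equation}\label{contour}
\int\chi\,d\nu=-\frac p{2\pi i}\int_\gamma\chi(x)\,Y\,d\log x .
\end{equation}

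Let $\cG$ be the Banach space of holomorphic functions on $\{0<|x|<3,\ |\arg x|<\beta\}$ with finite norm $\sup|x|^{-\beta}|g(x)|$. The small constant $\beta>0$ depends only on $p$ and is chosen in Proposition~\ref{prop:inv}. The kernel $\Lambda$ is holomorphic and $O(\min(1,|x|))$ for $|\arg x|\le3\pi/(2p)$. Hence $G\in\cG$, and $G$ depends continuously on $t$.

For arbitrary $G\in\cG$, $L$, and even periodic $P$ near the actual ones, we define $x(z)$ and $Y(z)$ by the convolutions, and $\int\chi\,d\nu$ by \eqref{contour}. The integral converges, because $Y=O(|z|^{2\beta/p})$ at $0$, and $\int\Lambda(\cdot/x')\,d\nu(x')$ belongs to $\cG$. We call \emph{the system} the three equations
\begin{equation}\label{system}
P=K*G(x),\qquad G=x^{1+\alpha}+\int\Lambda(\cdot/x')\,d\nu(x'),\qquad t=\int d\nu .
\end{equation}
When $L<\infty$ and $z$ is rescaled so that the period is fixed, the system is analytic in $(P,G,L)$, with the sup norm on $P$.

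\begin{Lemma}\label{lem:tip}
We have $x'(z)\ne0$ on $\Im z=1/2$. If $L<\infty$, then $Y$ is holomorphic at $z=L$ and $Y'(L)\ne0$.
\end{Lemma}

\begin{proof}
Since $P$ is positive and analytic, $x(z)$ continues across $\Im z=1/2$. A zero of $x'$ there would be a cusp of $\partial D$, which is impossible at points $f(\omega)$ with $\omega^p\neq1$. At $z=L+i/2$ the modulus $|x|$ is maximal, and Hopf's lemma applies.

The function $Y-G(x)/2$ is purely imaginary on $(0,2L)$. It extends by reflection and is odd about $L$. If $Y'(L)=0$, it is $O((z-L)^3)=O(|x-a|^{3/2})$. Then $Y$, as a function of $x$, has right derivative $G'(a)/2>0$ at $a$. But $Y=U+W$ is a convex function of $\log x$ on $(a,b]$, and its derivative vanishes at $b$ because $P'(L)=0$. So it is non-increasing, a contradiction.
\end{proof}

\subsection*{The limit $L\to\infty$}
Suppose that $L(t_*)=\infty$ for some $t_*\le t_c$, and take $t_*$ minimal. We shall see that such a point exists. At $t_*$ put $x_c=a=b$. Letting $s\to\infty$ in \eqref{chain} gives $G(x_c)=2x_c^2$. By \eqref{slope}, for every $G$ near this one the equations
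\[
G(x_*)=2x_*^2,\qquad 1+\cos\theta_G=x_*G'(x_*)/G(x_*)
\]
define $x_*$ and $\theta_G$ analytically, and at $t_*$ they take values $x_c$ and $\theta\in(0,\pi)$. Put
\begin{gather*}
y=P/x_*^2-1,\qquad v=\log(x/x_*),\\
N_1=\log(1+y)-y,\qquad N_2=G(x_*e^v)/x_*^2-2-2(1+\cos\theta_G)v .
\end{gather*}
Then \eqref{chain} becomes
\begin{equation}\label{yv}
v=K*(y+N_1)+h_L,\qquad y=K*\big(2(1+\cos\theta_G)v+N_2\big).
\end{equation}
The Fourier transform of $K$ is $1/(2\cosh\frac k2)$. Solving the linear part, we get $y=\sum_ny_0(\cdot-2nL)$, where
\begin{equation}\label{fix}
\begin{gathered}
y_0=E*F,\qquad E(s)=\frac{\cosh(\pi-\theta_G)s}{2\sin(\theta_G/2)\cosh\pi s},\\
F=2(1+\cos\theta_G)\big(K*(\mathbf 1_{[-L,L]}N_1)+h_\infty\big)+\mathbf 1_{[-L,L]}N_2 .
\end{gathered}
\end{equation}
Conversely, \eqref{fix} is an equation for $y_0$ which implies \eqref{chain}. Fix $\theta'\in(\theta/2,\theta)$, and let $\cE$ be the space of even continuous functions with finite norm $\sup e^{\theta'|s|}|y_0(s)|$.

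\begin{Lemma}\label{lem:decay}
As $t\uparrow t_*$, the function $y_0$ converges in $\cE$ to its value at $t_*$. The functions $e^{\theta_G|s|}y_0(s)$ are uniformly bounded, and tend to a constant $-A<0$ as $s\to\infty$ and $t\to t_*$. At $t_*$, as $\Re z\to+\infty$ with $|\Im z|\le3/4$,
\begin{equation}\label{tail}
y(z)\sim-Ae^{-\theta z},\qquad v(z)\sim-\frac{A}{2\cos(\theta/2)}\,e^{-\theta z}.
\end{equation}
\end{Lemma}

\begin{proof}
By the continuity of $\Psi$, the functions $y$ and $v$ differ from their values at $t_*$ by $o(1)$, uniformly on $[-L,L]$. Given $\varepsilon$, there is thus $s_0$ such that $|y|,|v|\le\varepsilon$ for $s_0\le|s|\le L$ and $t$ near $t_*$. Take $\theta''\in(\theta',\theta)$, and let $\mathcal N=\sup e^{\theta''|s|}|y_0|$, which is finite when $L<\infty$. Since $N_1$ and $N_2$ are quadratic, \eqref{fix} gives $\mathcal N\le C(s_0)+C\varepsilon\mathcal N$. So $\mathcal N$ stays bounded.

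It follows that $|F(s)|\le Ce^{-\theta_1|s|}(1+\log^+|s|^{-1})$ for some $\theta_1\in(\theta,\pi)$. Dominated convergence in \eqref{fix} now gives the first two claims, except for the sign of
\[
A=-\frac1{2\sin(\theta/2)}\int e^{\theta s}F(s)\,ds\qquad(t=t_*).
\]

Let $t=t_*$. Then $y\le0$, so $A\ge0$. If $A=0$, then $y$ and $v$ are $O(e^{-\theta_1s})$. To exclude this, let $\lambda_0>0$ be the abscissa of convergence of $\hat v(\lambda)=\int e^{\lambda s}v\,ds$. Since $-v=K*|\log(1+y)|+|h_\infty|$, we have $\lambda_0\le\pi$, and $\hat y$ converges for $0<\lambda<\lambda_0$. Hence $\hat N_1$ and $\hat N_2$ converge beyond $\lambda_0$. From \eqref{yv},
\[
2(\cos\lambda-\cos\theta)\,\hat v=\hat N_2+2\cos\tfrac\lambda2\,\hat N_1+4\cos^2\tfrac\lambda2\,\hat h_\infty,
\qquad \hat h_\infty=-\frac{2\pi}{p\lambda}\tan\frac\lambda2 .
\]
The right-hand side is holomorphic at $\lambda_0$. By Landau's theorem, the Laplace transform of a function of constant sign is singular at its abscissa. So $\lambda_0=\theta$ and $A>0$.

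Equations \eqref{yv} give \eqref{tail} first on the real line, then for $|\Im z|<1/2$, and then for $|\Im z|<1$ by moving the line of integration near $\Re z$.
\end{proof}

\section{The linearised equations}\label{sec:lin}

In this section, either $L(t)<\infty$ or $t=t_*$. Take $g\in\cG$, real on the real axis, and $M\in\RR$. With the convention $1/\infty=0$, put
\begin{equation}\label{eta}
\psi(x)=\int_a^xg(x')\frac{dx'}{x'}-\frac{\pi M}{pL},\qquad
\eta(z)=-\frac{i\pi}2\int_\RR\frac{\psi(x(s))\,ds}{\sinh^2\pi(z-s)} .
\end{equation}
By Poisson's formula $\eta=\Phi'$, where $\Phi$ is holomorphic in $0<\Im z<1/2$, has bounded real part, and satisfies
\[
2\Re\Phi=\psi(x)\ \text{ on }\RR,\qquad\Re\Phi=0\ \text{ on }\RR+\tfrac i2 .
\]
We take $\Phi$ real on the imaginary axis. Moving the line of integration shows that, in the closed strip, $\eta=O(|z|^{2\beta/p-1})$ at $0$. If $L=\infty$, it also shows that $\eta=O(e^{-\theta|\Re z|})$ at infinity, by \eqref{tail}.

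Let $\sigma_{g,M}$ be the image under $x(s)$ of the measure $-\frac p\pi\Im\eta(s)\,ds$ on $(0,L)$, plus the atom $M\delta_a$ if $L=\infty$. A constant $\psi=c$ gives $\eta=ic$, so in all cases
\begin{equation}\label{sigma}
\int\chi\,d\sigma_{g,M}=\int\chi\,d\sigma_{g,0}+M\Big(\chi(a)+\frac{m_L(\chi)}L\Big),\qquad
m_L(\chi)=\int_0^L\big(\chi(x(s))-\chi(a)\big)ds .
\end{equation}
As in \eqref{contour}, $\int\chi\,d\sigma_{g,0}=-\frac p{2\pi i}\int_\gamma\chi(x)\eta\,dz$, with $\eta$ taken at $M=0$. Define
\[
T(g,M)=\Big(g-\int\Lambda(\cdot/x')\,d\sigma_{g,M}(x'),\ \int d\sigma_{g,M}\Big),\qquad
\mathcal Cg=\int\Lambda(\cdot/x')\,d\sigma_{g,0}(x').
\]

\begin{Lemma}\label{lem:tangent}
Consider a real solution of the linearisation of \eqref{chain}, with $\delta G=g$. If $L<\infty$ we allow $L$ to vary; if $L=\infty$ we require $\delta y\in\cE$. Then $\delta\nu=\sigma_{g,M}$ for some $M$, and $M=0$ if $L=\infty$. If $g=0$ and $M=0$, the solution is zero.
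\end{Lemma}

\begin{proof}
Take variations at fixed $z$, and put $\eta=\delta Y\,(\log x)'-\delta\log x\;Y'$. This function is periodic, even when $L$ varies. On $\RR$, $x$ is real and $2\Re Y=G(x)$, so $2\Re\eta=g(x)(\log x)'$. On $\RR+i/2$, $Y$ is real and $2\Re\log x=\log Y$, so $\Re\eta=0$. Also $\eta=O(|z|^{2\beta/p-1})$ at $0$. Hence $\eta$ is given by \eqref{eta}, for some value of the constant $\psi(a)$. If $L=\infty$ then $\eta$ decays at infinity, so $\psi(a)=0$. Varying \eqref{contour} and integrating by parts gives $\delta\nu=\sigma_{g,M}$.

Suppose that $\eta=0$. Then $\delta X/X'=\delta Y/Y'$. This odd function has no pole at $2L\ZZ$, where $\delta X$ vanishes. By Lemma~\ref{lem:tip} it has no other pole in $|\Im z|\le1/2$. It is real on $\RR$ and on $\RR+i/2$, so it is entire with period $i$. It grows at most linearly if $L<\infty$, and at most like $e^{\theta|z|}$ if $L=\infty$. It is therefore constant, hence zero. So $\delta x$, $\delta P$ and $\delta L$ vanish.
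\end{proof}

\begin{Proposition}\label{prop:inv}
The operator $1-\mathcal C$ is Fredholm of index $0$, and $T$ is invertible.
\end{Proposition}

\begin{proof}
\emph{The Fredholm property.} Remove from $\gamma$ two short end segments. What remains contributes to $\mathcal Cg$ a function that is holomorphic in a larger sector and $O(|x|)$. This part of $\mathcal C$ is compact, by Montel's theorem.

On the end segments, $x=\varrho e^{\pm i\pi/p}$. Integrating \eqref{eta} by parts, and using that $x(z)$ is asymptotic to a multiple of $z^{2/p}$, we find as $\tau\downarrow0$
\[
|\eta(i\tau)|\le(1+o(1))\frac{\|g\|}{p}\int_\RR\frac{x(s)^\beta\,ds}{\pi(s^2+\tau^2)},
\quad\text{that is,}\quad
|\eta\,dz|\le\frac{1+o(1)}{2\cos(\pi\beta/p)}\,\|g\|\,\varrho^\beta\,\frac{d\varrho}\varrho .
\]
The two segments carry the same $\eta$ and have opposite orientations. So we must bound
\[
\frac p{2\pi}\int_0^\infty\Big|\Lambda\Big(\frac x\varrho e^{i\pi/p}\Big)-\Lambda\Big(\frac x\varrho e^{-i\pi/p}\Big)\Big|\Big(\frac\varrho{|x|}\Big)^\beta\frac{d\varrho}\varrho .
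\]
The terms $X/(X-1)$ cancel. For $\beta=0$ and $x>0$ the rest is a Poisson integral, equal to $1-\alpha$. Thus, for $\beta$ small and the segments short enough, this part of $\mathcal C$ has norm less than $1$. Hence $1-\mathcal C$ and $T$ are Fredholm of index $0$.

\emph{Potentials.} Let $T(g,M)=0$, and put $\sigma=\sigma_{g,M}$, which has mass $0$. Then $\Phi$ is a single-valued function of $X\in\cD\setminus[0,a^p]$. Define
\[
\Phi_W=\frac1p\int\log(X-X')\,d\sigma(x'),\qquad
\Phi_J=-\frac1p\int\log(J-J')\,d\sigma(x'),\qquad\Phi_U=\Phi-\Phi_W .
\]
As functions of $\zeta$, the first is holomorphic outside $C_0$ and the second inside. On the upper half of $C_0$, the imaginary parts of $\Phi$, $\Phi_W$ and $\Phi_J$ all equal $-\frac\pi p\sigma([0,x])$. So $\Phi_U$ is real on the cut, and is holomorphic in $\cD$ by reflection.

The equation $g=\int\Lambda\,d\sigma$ integrates to $2\Re\Phi=\Re\Phi_W+\Re\Phi_J+\text{const}$ on $C_0$. Thus $\Phi_J$, plus a constant, continues $2\Phi-\Phi_W$ across $C_0$. We obtain a function $\Phi_Z$, holomorphic in $|\zeta|<\rho$, such that
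\[
2\Phi=\Phi_Z+\Phi_W,\qquad2\Phi_U=\Phi_Z-\Phi_W\qquad\text{on }\zeta=\rho e^{i\varphi}.
\]

\emph{The area identity.} On this circle $\Phi_Z=\sum_{k\ge0}a_ke^{ik\varphi}$ and $\Phi_W=\sum_{k\ge1}b_ke^{-ik\varphi}$, with real coefficients. By Parseval's formula,
\begin{equation}\label{area}
\int_0^{2\pi}\Re\Phi\;d\Im\Phi=\frac\pi4\sum_kk(a_k^2-b_k^2)=\int_0^{2\pi}\Re\Phi_U\;d\Im\Phi_U .
\end{equation}
The circle corresponds to $\partial\cH$. Recall that $\cH\subset\cD$ and that $\Re\Phi=0$ on $\partial\cD$. By Green's formula, \eqref{area} says that
\[
-\int_{\cD\setminus\cH}\Big|\frac{d\Phi}{dX}\Big|^2dA=\int_\cH\Big|\frac{d\Phi_U}{dX}\Big|^2dA .
\]
So $\Phi$ is constant. Hence $\psi=0$ and $g=0$, and then $M=\int d\sigma=0$.

When $L<\infty$ all these functions are analytic on the circle, and the last two steps need no justification. Let $L=\infty$. By \eqref{tail}, $d\Phi/dX$ is bounded near $a^p$, and $\Re\Phi$ vanishes at that point. In particular $\sigma_{g,0}$ has bounded density near $a$. So $\Phi_W$ is $\frac Mp\log(X-a^p)$ plus a function whose derivative is at most logarithmic in the distance to the cut, and $\Phi_W,\Phi_Z$ belong to the Hardy spaces $H^2$.

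As $X(\zeta)-a^p$ has a double zero at $\rho$, the functions $\Re\Phi$ and $\Im\Phi_U$ are Lipschitz and periodic in $\varphi$. The functions $\Im\Phi$ and $\Re\Phi_U$ are in $L^2$. This proves \eqref{area}, after an integration by parts on the left. For Green's formula in $\cH$, cut off the cusp at distance $\varepsilon$ from $a^p$. The cross-section has length $O(\varepsilon^{3/2})$ and contributes $O(\varepsilon^{1/2}|\log\varepsilon|)$.
\end{proof}

\section{The number of Eulerian orientations of $p$-angulations}\label{sec:asy}

\begin{Proposition}\label{prop:reg}
If $L(t_0)<\infty$, then the solution $(P,G,L)$ and the series $\Q$ continue analytically to a neighbourhood of $t_0$. We have $\partial_t\nu=\sigma_{g_t,M_t}$, where $g_t=\partial_tG$ and $T(g_t,M_t)=(0,1)$.
\end{Proposition}

\begin{proof}
Linearise the first and third equations of \eqref{system} in $(P,L)$. This operator is Fredholm of index $0$, since convolution with $K$ is compact on periodic functions. For a vector in its kernel we have $g=0$, so $M=\delta t=0$, and Lemma~\ref{lem:tangent} shows that the vector is zero. We can therefore eliminate $(\delta P,\delta L)$ from the full linearised system.

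The remaining operator on $\delta G$ is a finite rank perturbation of $1-\mathcal C$, and it is injective because $T$ is. So the implicit function theorem applies. By continuity it describes the actual solution, and \eqref{Qlin} continues $\Q$.
\end{proof}

By Pringsheim's theorem $L(t_c)=\infty$, so the point $t_*$ exists. From now on $t\uparrow t_*$, the symbols $T_*$, $\mathcal C_*$, $\sigma^*$, $m_\infty$ refer to $t_*$, and $\delta$ denotes small positive constants. Put
\[
d_t=\|y_0(t)-y_0(t_*)\|_\cE+\|G(t)-G(t_*)\|_\cG+e^{-\delta L},
\]
which tends to $0$. For $|\Re z|\le L$ and $|\Im z|\le1/4$, the function $v(z)$ differs from its value at $t_*$ by $O(d_te^{-\delta|z|})$. By \eqref{eta} with $M=0$, the corresponding difference for $\eta$ is $O(\|g\|d_te^{-\delta|z|})$ on the horizontal part of $\gamma$, and $O(\|g\|d_t|z|^{2\beta/p-1})$ on the vertical parts. With \eqref{sigma} this gives
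\begin{equation}\label{cont}
\int\chi\,d\sigma_{g,M}=\int\chi\,d\sigma^*_{g,M}+\frac ML\,m_\infty(\chi)+O\big(d_t(\|g\|+|M|)\big).
\end{equation}
This holds for $\chi=x^k$ with $k\ge0$ fixed, and in the norm of $\cG$ for $\chi(x')=\Lambda(\cdot/x')$. In particular $T\to T_*$, so $(g_t,M_t)$ tends to $(g_*,M_*)=T_*^{-1}(0,1)$.

\begin{Lemma}\label{lem:M}
We have $M_*>0$, and $1-\mathcal C_*$ is invertible.
\end{Lemma}

\begin{proof}
For $p\mid k$, the derivative $w_k'(t)$ tends to $\int x^kd\sigma^*_{g_*,M_*}=x_c^k(M_*+O(1/k))$, because $\sigma^*_{g_*,0}$ has bounded density near $x_c$. By Lemma~\ref{lem:pos}(3) this limit is at least $ck^{-1/2}x_c^k$. Hence $M_*>0$.

If $g=\mathcal C_*g$, then $T_*(g,0)$ is a multiple of $(0,1)$. So $(g,0)$ is a multiple of $(g_*,M_*)$, and $g=0$.
\end{proof}

\begin{Lemma}\label{lem:sector}
We have $d_t=O(e^{-\delta L})$. For $t$ near $t_*$, both $t$ and $\Q(t)$ are functions of $L$, and they extend to bounded holomorphic functions in a sector $|\arg L|<\delta$, $|L|>L_1$.
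\end{Lemma}

\begin{proof}
Write $L=\varkappa L_0$ with $L_0$ real, and substitute $z\mapsto\varkappa z$ in \eqref{fix} and in the second equation of \eqref{system}. The kernels become $\varkappa K(\varkappa s)$ and $\varkappa E(\varkappa s)$, the function $h_\infty$ becomes $\frac2p\log\tanh\frac\pi2\varkappa|s|$, and the period is $2L_0$. We use the path $\gamma$ in the new variable.

We obtain a fixed point equation for $(y_0,G)$ in the complex space $\cE\times\cG$. Its right-hand side is holomorphic in $(y_0,G,\varkappa)$ on a fixed ball around $(y_0(t_*),G(t_*),1)$. It is bounded there uniformly for large $L_0$, since $\theta'<\theta$ and $(\log x)'$ decays exponentially along $\gamma$.

This right-hand side differs from its value at $L_0=\infty$ by $O(e^{-\delta L_0})$. Indeed, on $[-L_0,L_0]$ the translates change $y$ and $v$ by $O(e^{-\theta'(2L_0-|s|)})$, and so change $N_1,N_2$ by $O(e^{-2\theta'L_0})$. The cut-off removes terms $O(e^{-2\theta'|s|})$ with $|s|>L_0$. In \eqref{contour} these changes contribute $O(e^{-\delta L_0})$.

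At $L_0=\infty$ and $\varkappa=1$, the linearisation of \eqref{fix} in $y_0$ is the identity minus a compact operator, because the derivatives of $N_1,N_2$ decay at infinity. It is injective by Lemma~\ref{lem:tangent}. By the same lemma, eliminating $\delta y_0$ leaves $1-\mathcal C_*$, which is invertible.

The implicit function theorem gives a locally unique solution for $|\varkappa-1|<\delta$ and large $L_0$. It is holomorphic in $\varkappa$, and within $O(e^{-\delta L_0})$ of the solution for $L_0=\infty$. For real $\varkappa$, Lemma~\ref{lem:decay} shows that it is the actual solution at any $t$ near $t_*$ with $L(t)=\varkappa L_0$; such a $t$ exists by continuity. So $\int d\nu$ and \eqref{Qlin} give uniformly bounded holomorphic functions on the discs $|L-L_0|<\delta L_0$. They agree on the real axis, and hence patch together.
\end{proof}

\begin{Proposition}\label{prop:real}
There are constants $c>0$, $B_0$, $B_1>0$ and $B_2$ such that, for real $L\to\infty$,
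\[
t_*-t\sim c\,Le^{-2\theta L},\qquad \Q'(t)=B_0-\frac{B_1}{L+B_2}+O(e^{-\delta L}).
\]
\end{Proposition}

\begin{proof}
Consider
\[
S=\int_a^bY\,\frac{dx}x+\frac{x_*^2-b^2}2-\frac12\int_a^{x_*}G\,\frac{dx}x .
\]
In $dS/dt$ the boundary terms cancel, since $Y(a)=G(a)/2$, $Y(b)=b^2$ and $G(x_*)=2x_*^2$. Therefore
\begin{equation}\label{dS}
\frac{dS}{dt}=\Phi(L+\tfrac i2)-\Phi(L)-\frac12\int_a^{x_*}g_t\frac{dx}x=\frac{\pi M_t}{2pL}+O(e^{-\delta L}).
\end{equation}
On the other hand, $\theta_G=\theta+O(e^{-\delta L})$ by Lemma~\ref{lem:sector}. Put $\varepsilon=Ae^{-\theta L}/\cos(\theta/2)$. Lemma~\ref{lem:decay} and Poisson's formula give, uniformly for $z=L+i\tau$ with $0\le\tau\le1/2$,
\[
v=-\varepsilon\cos\theta\tau+o(\varepsilon),\qquad
Y/x_*^2-1=-2\varepsilon\cos\tfrac\theta2\,\cos\theta(\tfrac12-\tau)+o(\varepsilon).
\]
The function $v$ is monotone on this segment. Expanding $S$ to second order,
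\[
\frac S{x_*^2}=\int_L^{L+i/2}\Big(\frac Y{x_*^2}-1\Big)dv-v(L+\tfrac i2)^2+\frac{1+\cos\theta}2\,v(L)^2+o(\varepsilon^2)
\sim-\frac{\theta\sin\theta}4\,\varepsilon^2 .
\]
So $L\sim\log(1/|S|)/(2\theta)$. By \eqref{dS}, $dt/dS$ is asymptotic to a positive multiple of $\log(1/|S|)$. Integrating proves the first claim.

By \eqref{cont} and Lemma~\ref{lem:M}, we have $g_t=M_t(g_0+g_1/L)+O(e^{-\delta L})$ for two fixed functions $g_0,g_1\in\cG$. Hence, for $\chi=(x/x_c)^k$ with $k\geq 0$,
\[
\frac d{dt}\int\chi\,d\nu=M_t\Big(n_0(\chi)+\frac{n_1(\chi)}L\Big)+O(e^{-\delta L}),
\]
where $n_0(\chi)=\int\chi\,d\sigma^*_{g_0,1}$ and $n_1(\chi)=\int\chi\,d\sigma^*_{g_1,0}+m_\infty(\chi)$. For $k=0$ the left-hand side is $1$, which determines $M_t$. With $B_2=M_*n_1(1)$ we get
\begin{equation}\label{mob}
\frac d{dt}\int\chi\,d\nu=M_*n_0(\chi)+M_*\frac{n_1(\chi)-B_2n_0(\chi)}{L+B_2}+O(e^{-\delta L}).
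\end{equation}
By \eqref{Qlin}, $\Q'$ has the stated form, and $B_1\ge0$ because $\Q'$ increases.

It remains to exclude $B_1=0$. As $k\to\infty$ we have $m_\infty(\chi)\to-\infty$, while the other terms of $n_0(\chi)$ and $n_1(\chi)$ stay bounded. By \eqref{mob}, there is thus a multiple $k$ of $p$ for which $w_k'(t_*)-w_k'(t)$ has exact order $1/L$. Since $\Q=\sum u_kw_k$, the coefficients of $\Q$ dominate those of $t^jw_k$ for some $j\ge0$. Therefore $\Q'(t_*)-\Q'(t)\ge t_*^j(w_k'(t_*)-w_k'(t))$, and $B_1>0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:domain}]
We use the following fact. If $\mathcal F$ is bounded and holomorphic in a sector as in Lemma~\ref{lem:sector}, and is $O(e^{-\lambda L})$ on the real axis, then it is $O(|e^{-\lambda L}|)$ in every half-strip $|\Im L|\le C$. To see this, apply the Phragm\'en--Lindel\"of principle to $\mathcal F(L)e^{\lambda L\pm i\lambda'L}$, with $\lambda'$ large, in the two halves of the sector.

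Let $\Delta=t_*-t$. Taking $\mathcal F=\Delta/L$ and using Vitali's theorem, we get $\Delta\sim cLe^{-2\theta L}$ and $d\Delta/dL\sim-2\theta\Delta$ in every half-strip. Taking next
\[
\mathcal F=\frac{d\Q}{dL}+\Big(B_0-\frac{B_1}{L+B_2}\Big)\frac{d\Delta}{dL},
\]
we see that the expansion of $\Q'$ in Proposition~\ref{prop:real} holds in every half-strip. It can therefore be differentiated.

The map $L\mapsto\log\Delta=-2\theta L+\log L+\log c+o(1)$ is univalent on a sufficiently distant half-strip. If this half-strip is wide enough, its image contains all points with $|\Im\log\Delta|<\pi$ and sufficiently negative real part. So $\Q$ continues to a neighbourhood of $t_*$ slit along $[t_*,\infty)$, in which
\[
\Q''(t)\sim\frac{B_1}{2\theta L^2\Delta}\sim\frac{2\theta B_1}{(t_*-t)\log^2(t_*-t)} .
\]
In particular $\Q$ is singular at $t_*$, so $t_*=t_c$.

With Lemma~\ref{lem:aper}, $\widetilde\Q$ is analytic in a $\Delta$-domain at $s_c$, where $\widetilde\Q''(s)$ is asymptotic to a positive multiple of $(1-s/s_c)^{-1}\log^{-2}(1-s/s_c)$. By the transfer theorems \cite[Thms.~VI.2 and~VI.3]{FS}, the $n$th coefficient of such a function is asymptotic to the same multiple of $s_c^{-n}/(\log n)^2$. This proves Theorem~\ref{thm:main}.

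For $t<t_c$ we have $L<\infty$, so $\partial D$ is analytic by Lemma~\ref{lem:tip}. At $t_c$, \eqref{tail} shows that $x_c-x(z)$ is asymptotic to a positive multiple of $e^{-\theta z}$ for $|\Im z|\le1/2$. So $D$ has a corner of angle $\theta$ at $x_c$. It also gives $\Im Y(s)\sim-Ax_c^2\sin(\theta/2)e^{-\theta s}$, so the density of $\nu$ vanishes linearly. With Section~\ref{sec:dom}, this proves Theorem~\ref{thm:domain}.
\end{proof}

\section{Relation to earlier work and further problems}\label{sec:final}

\subsection*{Comparison with the solved cases}
The Schwarz function $Y/x$ of $\partial D$ is an involution, like the series that characterises 4-valent orientations in \cite{BEP2}. The cylinder of Section~\ref{sec:strip} plays the role of Kostov's torus \cite{Kostov,BEPZ}, although here it does not lead to explicit elliptic functions. The linear vanishing in Theorem~\ref{thm:domain} gives a second exponent that is independent of $p$: along multiples of $p$, $w_k(t_c)$ is asymptotic to a positive multiple of $x_c^k/k^2$.

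\subsection*{Sources of the method}
Section~\ref{sec:dec} is modelled on the gasket decomposition of Borot, Bouttier and Guitter \cite{BBG}, and Lemma~\ref{lem:aper} on the removal of melons in \cite{GS}. The link between two-matrix models and Schwarz functions appears in the work of Wiegmann, Zabrodin and their collaborators \cite{WZ}. The pair of conformal maps in Proposition~\ref{prop:G} was used by Claeys and Romano \cite{CR} for biorthogonal ensembles.

The closest precedent for Section~\ref{sec:strip} is the non-rigorous analysis of the infinite matrix chain by Matytsin and Zaugg \cite{MZ}, who read the logarithmic scaling from a fixed point of a functional equation with a given potential. In our problem the potential $G$ is itself unknown, which is why \eqref{slope} and \eqref{area} are needed. The latter is a form of the area principle behind Grunsky's inequalities. The construction of long periodic solutions near a homoclinic one, in Lemma~\ref{lem:sector}, follows a familiar idea from dynamical systems \cite{Lin}.

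\subsection*{Further questions}
We do not have closed forms for $\mu_p$, $\kappa_p$ or $\theta$. Proposition~\ref{prop:dec} extends to arbitrary weights on the face degrees, but Proposition~\ref{prop:G} uses the fact that there is only one degree. For which mixtures of degrees does \eqref{law} hold? Finally, our decompositions do not control vertex degrees. The law \eqref{law} for Eulerian orientations of $2d$-valent maps with $d\ge3$ remains open.

\end{document}
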